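\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{Bundle switching over open books}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\Es}{E^s}
\newcommand{\Ec}{E^c}
\newcommand{\Eu}{E^u}
\newcommand{\Ecs}{E^{cs}}
\newcommand{\Ecu}{E^{cu}}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\sig}{\sigma}
\newcommand{\ep}{\epsilon}
\newcommand{\ti}{\times}
\newcommand{\sans}{\setminus}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\qandq}{\quad\text{and}\quad}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem*{notation}{\textbf{Notation}}

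\begin{document}

\begin{abstract}
We construct partially hyperbolic diffeomorphisms with one-dimensional
center on $S^3 \ti \bbT^k$ for every $k \ge 2$. Thus, unlike in dimension
three, a closed manifold with abelian fundamental group can carry such a
system without being aspherical. The three-sphere may be replaced by any open
book with a suitable pseudo-Anosov monodromy, for instance by
$S^1 \ti S^2$ or by certain connected sums of lens spaces.
The same method gives systems with one-dimensional center and compact
center-unstable submanifolds on the product of a torus with a surface of
higher genus. All of the examples are dynamically incoherent.
\end{abstract}
\maketitle

\section{Introduction}

Among partially hyperbolic systems, those with a one-dimensional center are
the closest to being Anosov, and they are the natural candidates for a
topological classification. In dimension three the center is always
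one-dimensional, and much is known about the manifolds which carry these
systems \cite{HPsurvey}. This paper shows that the most basic of the
three-dimensional obstructions fails in higher dimensions, even when the
center is kept one-dimensional.

We call a diffeomorphism $f$ of a closed manifold $M$
\emph{partially hyperbolic} if it preserves a continuous splitting
$TM = \Es \oplus \Ec \oplus \Eu$ into non-zero bundles and, for some $n \ge 1$,
\[
    \|Df^n v^s\| < \min\{1, \|Df^n v^c\|\}
    \qandq
    \max\{1, \|Df^n v^c\|\} < \|Df^n v^u\|
\]
whenever $v^s \in \Es$, $v^c \in \Ec$ and $v^u \in \Eu$ are unit vectors at
the same point. Write $\Ecs = \Ec \oplus \Es$ and $\Ecu = \Ec \oplus \Eu$.
The system is \emph{dynamically coherent} if each of these two bundles is
tangent to an invariant foliation. A compact submanifold tangent to $\Ecu$ is
a \emph{cu-submanifold}.

By work of Brin, Burago and Ivanov \cite{BBI, BI}, there is no partially
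hyperbolic diffeomorphism of $S^3$. More generally, a closed 3-manifold
carrying one is covered by $\bbR^3$ \cite{Parwani}, so if its fundamental
group is abelian, then it is a torus. Nothing of the kind is true when the
center is large. The product of an Anosov map with the identity on any closed
manifold is partially hyperbolic, and there are even simply connected examples
\cite{GORH}.

The known systems with one-dimensional center are far more limited. To our
knowledge, each of them lives either on a manifold homeomorphic to an
infranilmanifold, or on a manifold whose fundamental group has exponential
growth. The second case includes the known Anosov flows, among them the recent
examples in \cite{FMP}. The constructions of Hammerlindl in \cite{Ham23} show
that partial hyperbolicity is very flexible from dimension four on, but they
enlarge the center, and he suggests that the case of a one-dimensional center
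may remain tractable. Our main result is that this case already contains
topology of a new kind.

\begin{thm} \label{thm:sphere}
    For every $k \ge 2$, each of the manifolds $S^3 \ti \bbT^k$ and
    $S^2 \ti \bbT^{k+1}$ supports a $C^\infty$ partially hyperbolic
    diffeomorphism with one-dimensional center.
\end{thm}

In particular, in every dimension five and higher there are such systems on
manifolds which have abelian fundamental group and are not aspherical.

Theorem \ref{thm:sphere} is a special case of a result on open books.
Let $S$ be a closed connected translation surface, with local coordinates
$(p,q)$, and let $Z$ be a non-empty finite set containing all of its cone
points. Call a homeomorphism $\phi : S \to S$ \emph{admissible} if
\begin{itemize}
    \item there is $\sig > 1$ such that in the local coordinates $\phi$ is
    affine with linear part $\diag(\sig^2, \sig^{-2})$, and
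    \item $\phi$ fixes each point of $Z$ and each horizontal ray leaving $Z$.
\end{itemize}
The mapping torus of $\phi$ on $S \sans Z$ has one end for each point of $Z$.
Suspending a horizontal ray determines a slope on this end. Let $N_\phi$ be
the closed 3-manifold given by Dehn filling every end along this slope.
Thus $N_\phi$ is an open book whose monodromy is pseudo-Anosov, with
orientable foliations, no interior singularities, and zero fractional Dehn
twist at each boundary component.

\begin{thm} \label{thm:book}
    If $\phi$ is admissible and $k \ge 2$, then there is a $C^\infty$
    partially hyperbolic diffeomorphism of $N_\phi \ti \bbT^k$ such that
    \begin{enumerate}
        \item $\dim \Es = 2$, $\dim \Ec = 1$ and $\dim \Eu = k$, and
        \item neither $\Ecs$ nor $\Ecu$ is tangent to a foliation.
    \end{enumerate}
\end{thm}

The manifolds $N_\phi$ include $S^3$, $S^1 \ti S^2$, infinitely many lens
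spaces, and infinitely many connected sums of two lens spaces.
None of these supports a partially hyperbolic diffeomorphism itself.

The method also bears on \cite[Question 1.4]{Ham23}, which asks which manifolds
support a system with one-dimensional center and a compact \emph{cs} or
\emph{cu}-submanifold. In dimension three, such a manifold has virtually
solvable fundamental group \cite{HHUtori}. This is no longer so in any higher
dimension.

\begin{thm} \label{thm:surface}
    If $S$ is a closed orientable surface of genus at least two and $k \ge 2$,
    then there is a $C^\infty$ partially hyperbolic diffeomorphism of
    $S \ti \bbT^k$ such that
    \begin{enumerate}
        \item $\dim \Ec = 1$,
        \item some fiber $\{z\} \ti \bbT^k$ is a cu-submanifold, and
        \item $\Ecu$ is not tangent to a foliation.
    \end{enumerate}
\end{thm}

All of our examples are skew products
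\[
    f(x,y) = \big( G(x),\ Ay + T(x) e \big),
\]
where $A$ is a hyperbolic toral automorphism and the base map $G$ has a
hyperbolic limit set. The base is much more strongly hyperbolic than the fiber.
Its unstable dimension takes two consecutive values, and the fiber makes up the
difference. Where the unstable dimension of $G$ is low, the center is a stable
direction of $A$. Where it is high, the center is an unstable direction of
$A$. The shear $T$ carries the center from the one to the other along the
wandering orbits.

This is the ``bundle switching'' mechanism discovered by F.~Rodriguez Hertz,
J.~Rodriguez Hertz and Ures \cite{HHU}, whose base is a north-south map of the
circle. It was developed further in \cite{Ham18, Ham23}. In particular,
\cite[\S 7]{Ham18} uses linear shears over a general base, at the cost of a
large center.

The main work here is to find the base. On a 3-manifold, it can have neither
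sinks nor sources, its stable and unstable manifolds must be transverse, and
some function must be monotone along the curves in which they meet. We place
derived-from-Anosov attractors on two pages of an open book, and repellers on
the two pages in between. The binding becomes an invariant circle of saddle
type, and each of its four separatrix annuli lies in one of the pages.

\medskip

The derived-from-Anosov construction is due to Smale \cite{Smale}.
Bonatti and Guelman \cite{BG} built structurally stable maps consisting of an
attractor and a repeller, starting from a transitive Anosov flow. Their maps are
already partially hyperbolic, and so cannot exist on $S^3$. In \cite{BGPY}, a
derived-from-Anosov attractor is glued directly to a repeller in dimension
three, but Pochinka \cite{Pochinka} showed that maps of that type are not
structurally stable. In our base, the saddles on the binding are what make
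transversality possible. Finally, Ures and Yu \cite{UY} obtain restrictions on
\emph{cu}-submanifolds of codimension one. Those in theorem \ref{thm:surface}
have codimension two.

The examples have attractors and so are not transitive.
It is asked in \cite{Ham23} whether a transitive skew product can have some
fibers tangent to $\Es \oplus \Eu$ and others tangent to $\Ec$.
A short argument of a standard kind shows that it cannot
(proposition \ref{prop:trans}). We leave the following questions open.

\begin{question}
    Does $N \ti \bbT^2$ support a partially hyperbolic diffeomorphism with
    one-dimensional center for every closed orientable 3-manifold $N$?
    Does some closed simply connected manifold support one?
\end{question}

Section \ref{sec:switch} gives conditions on the base under which the skew
product is partially hyperbolic. Section \ref{sec:surface} checks them in the
simplest case, that of surfaces, and section \ref{sec:book} checks them for
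open books. Section \ref{sec:sphere} identifies the manifolds in
theorem \ref{thm:sphere}. Section \ref{sec:incoherent} proves dynamical
incoherence, and section \ref{sec:trans} discusses transitivity.

\section{Switching over a hyperbolic base} \label{sec:switch}

We obtain the invariant splittings from the following theorem of Sacker and
Sell \cite{SS1, SS2}. See also \cite{Mane}.

\begin{thm} \label{thm:ss}
    Let $\Phi$ be a continuous automorphism of a vector bundle of finite rank,
    covering a homeomorphism of a compact metric space. Suppose that
    \begin{enumerate}
        \item no non-zero vector has a bounded $\Phi$-orbit, and
        \item the space of vectors with bounded forward orbit has the same
        dimension at all points of all minimal sets.
    \end{enumerate}
    Then $\Phi$ is hyperbolic: there is a continuous invariant splitting
    $F^- \oplus F^+$ such that $\|\Phi^n|_{F^-}\|$ and $\|\Phi^{-n}|_{F^+}\|$
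    tend to zero uniformly and exponentially as $n \to +\infty$.
\end{thm}

\begin{notation}
    Let $g$ be a diffeomorphism of a closed manifold $B$. A vector $v \in TB$
    is \emph{bounded} if $\sup_{n \in \bbZ} \|Dg^n v\| < \infty$.
    A point \emph{runs from $\Lam$ to $\Lam'$} if its $\alpha$-limit set lies
    in $\Lam$ and its $\omega$-limit set lies in $\Lam'$.
\end{notation}

Let $g : B \to B$ be a $C^\infty$ diffeomorphism and $\tau : B \to \bbR/\bbZ$
a $C^\infty$ function. Call $(g,\tau)$ a \emph{switching pair of index $d$} if
there are disjoint non-empty compact hyperbolic sets $\Lam_-$ and $\Lam_+$, with
unstable dimensions $d$ and $d+1$, such that the following hold.
\begin{enumerate}
    \item[(S1)] Every $\alpha$-limit set and every $\omega$-limit set lies in
    $\Lam_-$ or in $\Lam_+$.
    \item[(S2)] No point runs from $\Lam_-$ to $\Lam_+$.
    \item[(S3)] If there is a non-zero bounded vector at $x$, then $x$ runs
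    from $\Lam_+$ to $\Lam_-$.
    \item[(S4)] If $v$ is a non-zero bounded vector, then the numbers
    $d\tau(Dg^n v)$, $n \in \bbZ$, are not all zero, and no two of them have
    opposite signs.
\end{enumerate}
Note that a hyperbolic set carries no non-zero bounded vectors.

Fix $k \ge 2$ and a matrix $A \in SL(k,\bbZ)$ with real eigenvalues
\[
    0 < \lam_1 < 1 < \lam_2 < \cdots < \lam_k.
\]
For instance, take the companion matrix of
$(-1)^k + \prod_{i=0}^{k-1} (x - iL)$ for a large integer $L$.
Write $w^1, \ldots, w^k$ for the coordinates of $w \in \bbR^k$ in a basis of
eigenvectors, and choose $e \in \bbZ^k$ with $e^1 \ne 0$ and $e^2 \ne 0$.
For $\ell \ge 1$, put $G = g^\ell$ and $T = \sum_{i=0}^{\ell-1} \tau \circ g^i$,
and define
\begin{equation} \label{eq:f}
    f : B \ti \bbT^k \to B \ti \bbT^k, \quad
    (x,y) \mapsto \big( G(x),\ Ay + T(x) e \big).
\end{equation}

\begin{prop} \label{prop:switch}
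    If $(g,\tau)$ is a switching pair of index $d$ and $\ell$ is large, then
    $f$ is partially hyperbolic with $\dim \Ec = 1$ and $\dim \Eu = d+k-1$.
\end{prop}

\begin{proof}
    The maps $g$ and $G$ have the same bounded vectors, and $(G,T)$ again
    satisfies (S1)--(S4). Fix $\Theta > \max\{\lam_k, \lam_1^{-1}\}$, and take
    $\ell$ so large that on $\Lam_- \cup \Lam_+$ the derivative $DG$ expands
    the unstable bundle, and $DG^{-1}$ expands the stable bundle, by a factor
    greater than $\Theta$. The corresponding cone estimates hold on a
    neighbourhood of $\Lam_- \cup \Lam_+$, and every orbit eventually stays in
    this neighbourhood. Hence, for each $v \in TB$, as $n \to +\infty$,
    \begin{equation} \label{eq:gap}
        \text{either} \quad \|DG^n v\| \to 0
        \quad \text{or} \quad \liminf \Theta^{-n} \|DG^n v\| > 0,
    \end{equation}
    and the same is true of $G^{-1}$.

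    The derivative of $f$ does not depend on $y$, so we may regard it as the
    automorphism
    \[
        Df(v,w) = \big( DG\, v,\ Aw + dT(v)\, e \big)
    \]
    of the bundle $TB \oplus \bbR^k$ over $B$. Choose constants with
    \[
        \Theta^{-1} < \kappa_1^- < \lam_1 < \kappa_1^+ < 1
        < \kappa_2^- < \lam_2 < \kappa_2^+ < \lam_3,
    \]
    where $\lam_3$ stands for $\Theta$ if $k = 2$. Choose positive continuous
    functions $\kappa_1 < 1 < \kappa_2$ on $B$ such that $\kappa_j$ equals
    $\kappa_j^-$ near $\Lam_-$ and $\kappa_j^+$ near $\Lam_+$.
    For $j = 1,2$, we apply theorem \ref{thm:ss} to
    $\Phi_j = \kappa_j^{-1} Df$.

    Over $\Lam_-$ and $\Lam_+$, the map $\Phi_j$ is block triangular with
    hyperbolic diagonal blocks, and so is hyperbolic. Its unstable dimension is
    $d + (k-j+1)$ over $\Lam_-$ and $(d+1) + (k-j)$ over $\Lam_+$. These
    numbers agree, and every minimal set lies in $\Lam_- \cup \Lam_+$.
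    This verifies the second hypothesis of the theorem.

    For the first, suppose that a non-zero vector $(v,w)$ at $x$ has a bounded
    $\Phi_j$-orbit, and write $(v_n,w_n) = Df^n(v,w)$. Let $\kappa_\alpha$ and
    $\kappa_\omega$ be the values of $\kappa_j$ on the two limit sets of $x$.
    Then
    \[
        \|(v_n,w_n)\| = O(\kappa_\omega^n) \text{ as } n \to +\infty,
        \qquad
        \|(v_n,w_n)\| = O(\kappa_\alpha^n) \text{ as } n \to -\infty.
    \]
    If $v = 0$, then $w_n^i = \lam_i^n w^i$ for each $i$, and a non-zero
    coordinate gives $\kappa_\alpha < \lam_i < \kappa_\omega$. This means that
    $x$ runs from $\Lam_-$ to $\Lam_+$, contrary to (S2).

    If $v \ne 0$, then $v$ is bounded by \eqref{eq:gap}. By (S3),
    $\kappa_\omega < \lam_j < \kappa_\alpha$, and so $\lam_j^{-n} w_n^j$ tends
    to zero both as $n \to +\infty$ and as $n \to -\infty$. However,
    \[
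        \lam_j^{-n-1} w_{n+1}^j - \lam_j^{-n} w_n^j
        = \lam_j^{-n-1} e^j\, dT(v_n),
    \]
    so by (S4) this sequence is monotone and not constant. This is a
    contradiction.

    Thus $\Phi_j$ has a hyperbolic splitting $F_j^- \oplus F_j^+$ with
    $\dim F_j^+ = d+k+1-j$. As $\kappa_1 < \kappa_2$, we have
    $F_1^- \subset F_2^-$ and $F_2^+ \subset F_1^+$. Define
    \[
        \Es = F_1^-, \quad \Ec = F_2^- \cap F_1^+, \qandq \Eu = F_2^+.
    \]
    Then $\Ecs = F_2^-$, $\Ecu = F_1^+$ and $\dim \Ec = 1$. For large $n$ and
    unit vectors $v^s, v^c, v^u$ in these bundles at a point $x$,
    \[
        \|Df^n v^s\| < \prod_{i=0}^{n-1} \kappa_1(G^i x) < \|Df^n v^c\|
        < \prod_{i=0}^{n-1} \kappa_2(G^i x) < \|Df^n v^u\|.
    \]
    The first product is less than one and the second is greater than one, so
    $f$ is partially hyperbolic.
\end{proof}

\section{Surfaces} \label{sec:surface}

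Let $\phi : S \to S$ be admissible. Near a point $z \in Z$, we use coordinates
$(p,q)$ centered at $z$. They identify a punctured neighbourhood of $z$ with a
finite cover of a punctured disk. A positive diagonal matrix acts on this cover
by the lift which preserves each horizontal ray. In this sense,
$\phi = \diag(\sig^2, \sig^{-2})$ near $Z$.

Let $r$ be the distance to $Z$, and take $\delta > 0$ so small that the disks
of radius $\sig^4 \delta$ about the points of $Z$ are embedded and disjoint.
Let $\chi = \chi(r)$ be a smooth function which equals one near $Z$, vanishes
for $r \ge \delta$, takes values in $[0,1]$, and has $\chi' < 0$ wherever
$0 < \chi < 1$. Let $\Xi_s$ and $\Upsilon_s$ be the flows of the vector fields
$\chi\, q\, \partial_q$ and $\chi\, p\, \partial_p$.
The next lemma is the usual derived-from-Anosov construction, in the form that
we need.

\begin{lemma} \label{lemma:da}
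    Suppose $s > 2 \log \sig$ and put $\psi = \Xi_s \circ \phi$. Let $K$ be
    the set of points whose backward $\psi$-orbit does not converge to a point
    of $Z$. Then $K$ is a compact invariant subset of $S \sans Z$ which
    contains the $\omega$-limit set of every point of $S \sans Z$. Moreover,
    \[
        \psi^* dp = \sig^2 dp \qandq D\psi\, \partial_q = c\, \partial_q,
    \]
    where $c$ is a positive function with $c < 1$ on $K$. In particular, $K$ is
    hyperbolic.
\end{lemma}

\begin{proof}
    Near $Z$, the map $\psi$ is the expanding matrix
    $\diag(\sig^2, \exp(s) \sig^{-2})$. The points of $Z$ are therefore
    sources and $K$ is the complement of their basin. This gives every claim
    except that $c < 1$ on $K$.

    Let $x \in K$ and $y = \phi(x)$. If $r(y) \ge \delta$, then
    $c(x) = \sig^{-2}$. Otherwise, write $x = (p,q)$ and
    $\psi(x) = (\sig^2 p,\, m(p,q)\, q)$. Then
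    \[
        m = \sig^{-2} \exp \int_0^s \chi(\Xi_u y)\, du
        \qandq
        c = \sig^{-2} \exp \int_0^s (\chi + q\, \partial_q \chi)(\Xi_u y)\, du.
    \]
    Thus $c \le m$. Comparing solutions of $\dot q = \chi q$ shows that $m$ is
    non-increasing in $|p|$ and in $|q|$.

    Suppose $m(p,q) > 1$. As $m(\sig^{-2} p, q) > 1$ and $\psi$ is monotone on
    vertical lines, $\psi^{-1}(x) = (\sig^{-2} p, q')$ with $|q'| \le |q|$.
    The value of $m$ at this point is at least $m(p,q)$, so in fact
    $|q'| \le |q| / m(p,q)$. By induction, the backward orbit of $x$ converges
    to $Z$. The same is true if $q = 0$. Hence $m \le 1$ and $q \ne 0$.

    It remains to consider $m = 1$. Then the average of $\chi$ along the
    trajectory $\Xi_u y$ is $2 s^{-1} \log \sig$, which lies in $(0,1)$. The
    trajectory therefore meets the set $0 < \chi < 1$, where
    $q\, \partial_q \chi < 0$. Thus $c < m = 1$.
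\end{proof}

Exchanging $p$ and $q$, the lemma applies equally to
$\Upsilon_s \circ \phi^{-1}$.

\begin{proof}[Proof of items (1) and (2) of theorem \ref{thm:surface}]
    Write $S$ as a double cover $\pi : S \to \bbT^2$ branched over finitely
    many rational points, and let $Z$ be the set of ramification points. A
    suitable power of a linear Anosov map of $\bbT^2$ lifts to an admissible
    map $\phi$, where $(p,q)$ are pulled back from linear coordinates along the
    eigendirections. At points of $Z$, use $\zeta = \sqrt{p + iq}$ as a smooth
    coordinate.

    Define $g$ by $g^{-1} = \Upsilon_{4 \log \sig} \circ \phi^{-1}$.
    Near $Z$, we have $g(\zeta) = \sig^{-1} \zeta$, so $g$ is a smooth
    diffeomorphism with a sink at each point of $Z$. Let $\Lam_- = Z$, and let
    $\Lam_+$ be the set $K$ given by lemma \ref{lemma:da} for $g^{-1}$.
    Every other point runs from $\Lam_+$ to $\Lam_-$, so (S1)--(S3) hold with
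    $d = 0$.

    Let $\tau : S \to \bbR/\bbZ$ be the first coordinate of $\pi$. A non-zero
    bounded vector $v$ is based at a point whose backward orbit stays away from
    $Z$. As $g^* dq = \sig^{-2} dq$, it follows that $dq(v) = 0$. All iterates
    of $v$ are then multiples of $\partial_p$ of one sign. Since
    $d\tau(\partial_p)$ is a non-zero constant, (S4) holds.

    Now apply proposition \ref{prop:switch}. For $z \in Z$, the fiber
    $\{z\} \ti \bbT^k$ is invariant, and all eigenvalues of $A$ are greater
    than $\kappa_1^-$. The tangent bundle of this fiber is thus contained in
    $\Ecu = F_1^+$, and both have dimension $k$.
\end{proof}

\section{Open books} \label{sec:book}

In this section, we prove the following. Together with
proposition \ref{prop:switch}, it gives item (1) of theorem \ref{thm:book}.

\begin{prop} \label{prop:book}
    If $\phi$ is admissible, then $N_\phi$ carries a switching pair of index
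    one.
\end{prop}

We first define $g$ on the mapping torus
\[
    N^\circ = \big( (S \sans Z) \ti \bbR \big) \big/
    \ (x, t + 2\pi) \sim (\phi(x), t).
\]
Let $h : \bbR \to \bbR$ be the diffeomorphism which fixes every multiple of
$\pi/2$ and satisfies
\[
    \tan h(t) = \sig^{-3} \tan t.
\]
The points of $\pi\bbZ$ are attracting, with derivative $\sig^{-3}$, and the
points of $\pi/2 + \pi\bbZ$ are repelling, with derivative $\sig^3$. Let $J_A$
and $J_R$ be the open $\ep$-neighbourhoods of these two sets. Take $\ep$ so
small that the closures of $h^{-1}(J_A)$ and $J_R$ are disjoint and miss
$\pi/4 + (\pi/2)\bbZ$.

Choose smooth positive functions $a$ and $b$ on $\bbR$ such that
\begin{enumerate}
    \item $a(t + 2\pi) = \sig^2 a(t)$ and $b(t + 2\pi) = \sig^{-2} b(t)$,
    \item $a(t) |\cos t|$ is constant on each component of $\bbR \sans J_R$,
    and
    \item $b(t) |\sin t|$ is constant on each component of $\bbR \sans J_A$.
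\end{enumerate}
To do this, use the constants $\sig^j$ in (2) and $\sig^{-j}$ in (3) on
successive components, and interpolate. Define
\[
    \mu(t) = \log \frac{a(t) \cos t}{a(h(t)) \cos h(t)}
    \qandq
    \nu(t) = \log \frac{b(t) \sin t}{b(h(t)) \sin h(t)}.
\]
Both extend to smooth $2\pi$-periodic functions on $\bbR$. The function $\mu$
vanishes outside $J_R$ and equals $-3 \log \sig$ at the repelling points.
The function $\nu$ vanishes outside $h^{-1}(J_A)$ and equals $3 \log \sig$ at
the attracting points. For $\pi/4 \le t \le 9\pi/4$, put
\[
    \psi_t = \Xi_{\nu(t)} \circ \phi \circ \Upsilon_{\mu(t)}.
\]
Near the ends of this interval $\psi_t = \phi$, so the rule
$\phi \circ \psi_{t + 2\pi} = \psi_t \circ \phi$ extends the family smoothly to
all $t$. Therefore
\[
    g(x,t) = \big( \psi_t(x),\ h(t) \big)
\]
defines a diffeomorphism of $N^\circ$. The flow $\Xi$ preserves $p$ and the flow
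$\Upsilon$ preserves $q$. Hence, on $(S \sans Z) \ti \bbR$,
\begin{equation} \label{eq:forms}
    g^* dp = \sig^2 dp \ \text{ where } t \notin J_R,
    \qquad
    (g^{-1})^* dq = \sig^2 dq \ \text{ where } t \notin J_A.
\end{equation}
We call the surfaces $t \in \pi\bbZ$ the \emph{attracting pages} and the
surfaces $t \in \pi/2 + \pi\bbZ$ the \emph{repelling pages}. There are two of
each, and they cut $N^\circ$ into four \emph{chambers}. Each page and each
chamber is invariant.

We next attach the binding. Let $z \in Z$ have cone angle $2\pi n_z$, and put
$D(t) = \diag(a(t), b(t))$. For $x$ near $z$, let $\rho > 0$ and
$\theta \in \bbR / 2\pi n_z \bbZ$ be the polar coordinates of $D(t) x$.
By property (1), these are well defined on $N^\circ$. Put
\[
    X = \rho \cos t \qandq Y = \rho \sin t.
\]
Then $(X,Y,\theta)$ identifies a neighbourhood of the end of $N^\circ$ at $z$
with a solid torus minus its core $X = Y = 0$. Add this core. The meridian
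$\{\rho = \text{const},\ \theta = 0\}$ is the suspension of a horizontal ray, so
doing this for every $z$ produces $N_\phi$. The union of the cores is the
\emph{binding}.

Let $\gamma$ be the action of $\diag(\sig^2, \sig)$ on angles. It fixes the
multiples of $\pi/2$ and satisfies
$\tan \gamma(\theta) = \sig^{-1} \tan \theta$. Put
\[
    w(\theta) = \big( \sig^4 \cos^2 \theta + \sig^2 \sin^2 \theta \big)^{1/2},
\]
so that $\sig \le w \le \sig^2$.

\begin{lemma} \label{lemma:binding}
    Near the binding,
    \[
        g(X,Y,\theta) =
        \big( w(\theta) X,\ \sig^{-3} w(\theta) Y,\ \gamma(\theta) \big).
    \]
    In particular, $g$ extends to a $C^\infty$ diffeomorphism of $N_\phi$.
\end{lemma}

\begin{proof}
    Near $Z$, we have
    $\psi_t = \diag(\sig^2 \exp \mu(t),\ \sig^{-2} \exp \nu(t))$. Thus
    \[
        D(h(t))\, \psi_t\, D(t)^{-1}
        = \diag \Big( \frac{\sig^2 \cos t}{\cos h(t)},\
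        \frac{\sig^{-2} \sin t}{\sin h(t)} \Big)
        = \frac{\cos t}{\cos h(t)} \diag(\sig^2, \sig).
    \]
    So $g$ sends $\theta$ to $\gamma(\theta)$ and multiplies $\rho$ by
    $w(\theta) \cos t / \cos h(t)$. Multiplying the new value of $\rho$ by
    $\cos h(t)$ and by $\sin h(t)$ gives the formula.
\end{proof}

Near the binding, then, $X$ is expanded and $Y$ is contracted. The attracting
pages lie in $Y = 0$ and the repelling pages in $X = 0$. The fixed points on
the binding are of two types:
\begin{itemize}
    \item \emph{low saddles}, where $\sin \theta = 0$ and the eigenvalues along
    $X, Y, \theta$ are $\sig^2, \sig^{-1}, \sig^{-1}$, and
    \item \emph{high saddles}, where $\cos \theta = 0$ and the eigenvalues are
    $\sig, \sig^{-2}, \sig$.
\end{itemize}
On an attracting page, $g$ acts as $\Xi_{3 \log \sig} \circ \phi$. On a
repelling page, $g^{-1}$ acts as $\Upsilon_{3 \log \sig} \circ \phi^{-1}$.
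Lemma \ref{lemma:da} therefore gives a compact invariant set in each page. Let
$K_A$ be the union of these sets in the attracting pages, and $K_R$ their union
in the repelling pages. Define
\[
    \Lam_- = K_A \cup \{\text{low saddles}\}
    \qandq
    \Lam_+ = K_R \cup \{\text{high saddles}\}.
\]
Call a point \emph{exceptional} if it lies on an unstable separatrix of a low
saddle or on a stable separatrix of a high saddle. Near the binding, these
separatrices are given by $Y = \sin \theta = 0$ and by $X = \cos \theta = 0$.

\begin{lemma} \label{lemma:limit}
    The sets $\Lam_-$ and $\Lam_+$ are hyperbolic, with unstable dimensions one
    and two. An exceptional point runs from a low saddle to $K_A$, or from
    $K_R$ to a high saddle. Every other point outside $\Lam_- \cup \Lam_+$ runs
    from $\Lam_+$ to $\Lam_-$.
\end{lemma}

\begin{proof}
    On $K_A$, the derivative $Dg$ preserves the line spanned by $\partial_q$
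    and the plane $\ker dp$. It acts by a factor $c < 1$ on the line, by
    $\sig^{-3}$ on the plane modulo the line, and by $\sig^2$ on the quotient
    by the plane. Hence $K_A$ is hyperbolic with unstable dimension one.
    Reversing time, $K_R$ is hyperbolic with stable dimension one.

    Consider a point of $N^\circ$ which is not in a repelling page, and write
    $(x_n, t_n)$ for its orbit. Then $t_n$ converges to a point
    $t_* \in \pi\bbZ$. For $t$ near $t_*$, the maps $\psi_t^{-1}$ are uniform
    linear contractions on a fixed neighbourhood $U$ of $Z$. If $x_n \in U$ for
    infinitely many $n > 0$, then pulling back would show that $x_n \in Z$ for
    some $n$, which is impossible. The $\omega$-limit set is therefore a compact
    invariant subset of the page which misses $U$, and so it lies in $K_A$.
    In the same way, a point of $N^\circ$ which is not in an attracting page
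    has its $\alpha$-limit set in $K_R$.

    This settles the chambers. A point of an attracting page which is not in
    $K_A$ converges to the binding in backward time. By
    lemma \ref{lemma:binding}, it converges to a high saddle unless
    $\sin \theta = 0$, in which case it is exceptional. The repelling pages
    are similar. Finally, a point of the binding which is not fixed runs from
    a high saddle to a low saddle.
\end{proof}

This proves (S1) and (S2). To describe the bounded vectors, define near the
binding
\[
    P = |X| \cos \theta, \qquad Q = |Y| \sin \theta,
\]
and
\[
    V = X \sin^2 \theta\ \partial_X - Y \cos^2 \theta\ \partial_Y
    + \sin \theta \cos \theta\ \partial_\theta.
\]
By the definition of the coordinates and by lemma \ref{lemma:binding},
\begin{equation} \label{eq:PQ}
    P = a(t) |\cos t|\, p, \quad Q = b(t) |\sin t|\, q, \quad
    P \circ g = \sig^2 P, \quad Q \circ g = \sig^{-2} Q.
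\end{equation}
Where $XY \ne 0$, the forms $dP$ and $dQ$ are linearly independent, and $V$ is
the unique vector field with
\begin{equation} \label{eq:V}
    V(P) = V(Q) = 0 \qandq V\big( \log |Y/X| \big) = -1.
\end{equation}
As $g$ multiplies each of $P$, $Q$ and $Y/X$ by a constant, it preserves $V$
there. By continuity, $g$ preserves $V$ on a neighbourhood of the binding.
The zeros of $V$ are exactly the saddles and the exceptional points.

\begin{lemma} \label{lemma:bounded}
    There is a neighbourhood $\cU = \{\rho < \rho_0\}$ of the binding such that
    the following hold for every non-zero bounded vector $v$.
    \begin{enumerate}
        \item If $v$ is based in a chamber, then $dt(v) \ne 0$.
        \item If $v$ is based in $\cU$, then $v$ is a multiple of $V$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    Suppose $v$ is based at a point of $N^\circ$ with $t \notin J_R$.
    The forward orbit of this point keeps $t \notin J_R$ and stays in a compact
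    subset of $N^\circ$. By \eqref{eq:forms}, $dp(Dg^n v) = \sig^{2n} dp(v)$
    for $n \ge 0$. The same reasoning applies in backward time, and so
    \begin{equation} \label{eq:vanish}
        dp(v) = 0 \ \text{ if } t \notin J_R,
        \qquad
        dq(v) = 0 \ \text{ if } t \notin J_A.
    \end{equation}
    Since $J_R$ and $h^{-1}(J_A)$ are disjoint, every orbit in a chamber has a
    point with $t \notin J_R \cup J_A$. There, a bounded vector is a multiple
    of $\partial_t$. As $t \circ g = h \circ t$, item (1) follows.

    Now let $v$ be based at a point $(X,Y,\theta)$ close to the binding.
    Suppose $X \ne 0$. As long as $t \in J_R$, we have
    $|X| \le |Y| \tan \ep$, and $|Y|$ decreases under $g$. So the forward orbit
    remains close to the binding up to and including the first time at which
    $t \notin J_R$. At that time $dP$ is a multiple of $dp$, by \eqref{eq:PQ}
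    and the choice of $a$. Then \eqref{eq:vanish} and the relation
    $P \circ g = \sig^2 P$ give $dP(v) = 0$. Suppose instead that $X = 0$.
    Then the whole forward orbit remains close to the binding, and along it
    $g^* dX = w\, dX$ with $w \ge \sig$. So $dX(v) = 0$.
    Reversing time, $dQ(v) = 0$ if $Y \ne 0$, and $dY(v) = 0$ if $Y = 0$.

    In each case, $v$ is annihilated by two independent covectors, and both of
    them annihilate $V$. This proves item (2) where $V \ne 0$.

    It remains to show that $v$ cannot be based at a zero of $V$. The saddles
    are hyperbolic. At a point with $X \ne 0$ and $Y = \sin \theta = 0$, the
    conditions above show that $v$ is a multiple of $\partial_\theta$. Along
    the backward orbit of this point, $Dg^{-1}$ multiplies $d\theta$ by $\sig$,
    so $v$ is not bounded. The case $X = \cos \theta = 0$ is symmetric.
\end{proof}

Every exceptional orbit enters $\cU$, and $V$ vanishes on it there. Such an
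orbit therefore carries no non-zero bounded vector, and (S3) follows from
lemma \ref{lemma:limit}. Shrinking $\cU$, we assume that the formula in
lemma \ref{lemma:binding} is valid on both $\cU$ and $g^{-1}(\cU)$.

We now construct $\tau$. Away from the binding it will be $\cos^2 t$, which
equals $X^2 / (X^2 + Y^2)$ in the coordinates above. Let
$\eta : \bbR \to [0,1]$ be a smooth non-increasing function with $\eta(0) = 1$,
such that
\[
    H = \eta(X^2)\, \eta(Y^2)
\]
has compact support in $\cU$. Choose $\ep_1 > 0$ with $2 \ep_1 |\eta'| < 1$
everywhere. On $\cU$, define
\[
    F_+ = X^2 + \ep_1 H (1 + \sin^2 \theta), \quad
    F_- = Y^2 + \ep_1 H (1 + \cos^2 \theta), \quad
    \tau = \frac{F_+}{F_+ + F_-}.
\]
Setting $\tau = \cos^2 t$ outside $\cU$ gives a smooth function
$\tau : N_\phi \to \bbR$, which we reduce modulo $\bbZ$.

\begin{lemma} \label{lemma:tau}
    On $\cU$, we have $V(\tau) \ge 0$. The inequality is strict at points
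    where $V \ne 0$, $F_+ > 0$ and $F_- > 0$.
\end{lemma}

\begin{proof}
    We have
    \begin{gather*}
        V(X^2) = 2 X^2 \sin^2 \theta \ge 0, \qquad
        V(Y^2) = -2 Y^2 \cos^2 \theta \le 0, \\
        V(\sin^2 \theta) = 2 \sin^2 \theta \cos^2 \theta \ge 0.
    \end{gather*}
    Regard $F_+$ and $F_-$ as functions of $X^2$, $Y^2$ and $\sin^2 \theta$.
    By the choice of $\ep_1$, the partial derivatives of $F_+$ are
    respectively positive, non-positive, and equal to $\ep_1 H$. Those of
    $F_-$ are non-positive, positive, and equal to $-\ep_1 H$. Hence
    $V(F_+) \ge 0 \ge V(F_-)$, and
    \[
        V(\tau) = \frac{F_- V(F_+) - F_+ V(F_-)}{(F_+ + F_-)^2} \ge 0.
    \]
    Suppose $V \ne 0$. If $X \sin \theta \ne 0$, then $V(F_+) > 0$. If
    $Y \cos \theta \ne 0$, then $V(F_-) < 0$. Otherwise
    $\sin \theta \cos \theta \ne 0$ and $X = Y = 0$, so that $H = 1$ and
    $V(F_+) > 0$.
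\end{proof}

\begin{proof}[Proof of proposition \ref{prop:book}]
    Only (S4) remains. Let $v$ be a non-zero bounded vector and put
    $v_n = Dg^n v$.

    Suppose $v$ is based in a chamber. By item (1) of
    lemma \ref{lemma:bounded}, and since $h$ is increasing, the numbers
    $d(\cos^2 t)(v_n)$ are non-zero and have one sign. We may assume they are
    positive. If $v_n$ is based outside $\cU$, then $d\tau(v_n) > 0$. If it is
    based in $\cU$, then it is a multiple of $V$, and the multiple is positive
    because $V(\cos^2 t) > 0$ by \eqref{eq:V}. Both $F_+$ and $F_-$ are
    positive in a chamber, so again $d\tau(v_n) > 0$.

    Suppose $v$ is based in an attracting page. The base point is not in $K_A$,
    so its backward orbit converges to the binding. The part of the page in
    $\cU$ is invariant under $g^{-1}$. Hence there is $n_0$ such that $v_n$ is
    based in $\cU$ exactly when $n \le n_0$. For $n > n_0$ we have
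    $d\tau(v_n) = 0$, since $\cos^2 t$ is critical along the page. For
    $n \le n_0$, the vectors $v_n$ are all the same multiple of $V$, since $g$
    preserves $V$. By lemma \ref{lemma:tau}, the numbers $d\tau(v_n)$ do not
    change sign. They are non-zero for $n$ near $-\infty$, because $F_+$ and
    $F_-$ are positive near the binding.

    The repelling pages are treated in the same way, with time reversed. On the
    binding, every $v_n$ is the same multiple of $V$, and $V(\tau) > 0$ along
    the orbit.
\end{proof}

\section{The three-sphere} \label{sec:sphere}

We now identify some of the manifolds $N_\phi$. We use two standard facts about
open books \cite{Etnyre}. A Murasugi sum of open books gives the connected sum
of the manifolds. An annulus whose monodromy is the $m$-th power of a Dehn twist
gives $S^1 \ti S^2$ if $m = 0$, gives $S^3$ if $m = \pm 1$, and otherwise gives
a lens space with fundamental group of order $|m|$. In particular, plumbing on a
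Hopf band of either sign does not change the manifold.

Take $S = \bbT^2$ and
\[
    R = \begin{pmatrix} 1 & 1 \\ 0 & 1 \end{pmatrix}, \qquad
    L = \begin{pmatrix} 1 & 0 \\ 1 & 1 \end{pmatrix}.
\]
For $m, n \ge 1$, the matrix $\phi = R^m L^n$ is hyperbolic with positive
eigenvalues. Using coordinates $(p,q)$ along its eigendirections, it is
admissible for any non-empty finite set $Z$ of fixed points.

Suppose that $R^m$ and $L^n$ each fix $Z$ pointwise. Then $R^m$ fixes pointwise
the circles $\bbR/\bbZ \ti \{y\}$ through the points of $Z$. Keeping these
circles fixed, it is isotopic to a product of Dehn twists in the cylinders
between them. The same holds for $L^n$ and the circles $\{x\} \ti \bbR/\bbZ$,
with twists of the opposite sign.

To compare boundary twisting, consider the universal cover of the circle of
directions at a point of $Z$. These products of Dehn twists correspond to the
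lifts of $R^m$ and $L^n$ which have fixed points. Both lifts map the interval
$[0,\pi/2]$ into itself, so their product also has a fixed point. This is the
normalization used to define $N_\phi$. Therefore $N_\phi$ is the open book whose
page is the torus with a hole at each point of $Z$, and whose monodromy is the
product of all of these Dehn twists.

\begin{proof}[Proof of theorem \ref{thm:sphere}]
    Let $Z = \{0\}$ and $\phi = R^m L^n$. The open book is the plumbing of two
    annuli, with $m$ twists of one sign on the first and $n$ twists of the
    other sign on the second. For $m = n = 1$, this is the open book of the
    figure-eight knot, and $N_\phi = S^3$. Larger values of $m$ and $n$ give
    the lens spaces and connected sums mentioned in the introduction.

    Next let $Z = (\tfrac12 \bbZ / \bbZ)^2$ and $\phi = R^2 L^2$. The monodromy
    is a product of four Dehn twists, one along each of two horizontal and two
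    vertical circles of $\bbT^2$. The page is a neighbourhood of the union of
    these circles, which is a graph with eight edges. Four of the edges bound a
    square. Each of the other four belongs to exactly one of the circles, and
    each circle contains exactly one of them. The open book is thus obtained by
    plumbing four Hopf bands onto an annulus with trivial monodromy, and
    $N_\phi = S^1 \ti S^2$.

    In both cases, apply propositions \ref{prop:book} and \ref{prop:switch}.
\end{proof}

\section{Dynamical incoherence} \label{sec:incoherent}

The obstruction to a foliation is the one found in \cite{HHU}: two integral
manifolds merge. Foliations here are continuous, with $C^1$ leaves. Let $f$ be
as in proposition \ref{prop:switch}.

\begin{lemma} \label{lemma:merge}
    Suppose there are continuous arcs $c_1, c_2 : [0,1] \to B$ and a
    homeomorphism $\beta$ of $[0,1]$ such that
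    \begin{enumerate}
        \item $g \circ c_i = c_i \circ \beta$ for $i = 1,2$, and
        $\tau \circ c_1 = \tau \circ c_2$,
        \item $c_1(s) \ne c_2(s)$ for $0 < s < 1$, and $c_1(1) = c_2(1)$, and
        \item $\beta(s) < s$ for $0 < s < 1$, $c_i(0) \in \Lam_-$, and
        $c_i(1) \in \Lam_+$.
    \end{enumerate}
    Then no foliation is tangent to $\Ecs$. If instead $\beta(s) > s$ for
    $0 < s < 1$, $c_i(0) \in \Lam_+$ and $c_i(1) \in \Lam_-$, then no foliation
    is tangent to $\Ecu$.
\end{lemma}

\begin{proof}
    We prove the first claim. The second is proved in the same way using
    $f^{-1}$. Replace $\beta$ by $\beta^\ell$, so that
    $G \circ c_i = c_i \circ \beta$. Let $\hat T : [0,1] \to \bbR$ be a
    continuous lift of $T \circ c_1 = T \circ c_2$. Write $e = e_s + e_u$ for
    the decomposition of $e$ into stable and unstable vectors of $A$, and define
    \[
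        y(s) = - \sum_{n=0}^\infty \hat T(\beta^n s)\, A^{-n-1} e_u
        \qandq
        C_i(s) = \big( c_i(s), y(s) \big).
    \]
    The curves $C_i$ are continuous on $[0,1]$ and end at the same point
    $\xi = C_i(1)$. By induction,
    \[
        f^n(C_i(s)) = \Big( c_i(\beta^n s),\ \ y(\beta^n s)
        + \sum_{j=0}^{n-1} \hat T(\beta^j s)\, A^{n-1-j} e_s \Big).
    \]
    So the distance from $f^n(C_i(s))$ to $f^n(C_i(0))$ tends to zero,
    uniformly for $s$ in compact subsets of $[0,1)$. That is, $C_i|_{[0,1)}$ is
    a path in the stable manifold $W_i$ of a point of the hyperbolic torus
    $\{c_i(0)\} \ti \bbT^k$.

    Suppose there is a foliation tangent to $\Ecs$. On the torus
    $\{c_i(0)\} \ti \bbT^k$, the bundle $\Ecs = F_2^-$ is the stable bundle,
    since $1 < \kappa_2^- < \lam_2$. It is therefore uniformly contracted near
    this torus. It follows that a small enough plaque through any point of
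    $W_i$ is contained in $W_i$, and by dimension it is open in $W_i$. Hence
    $C_i|_{[0,1)}$ is a path in a single leaf. For $s$ near one, this path stays
    in a foliation chart about $\xi$, and so in one plaque. It converges to
    $\xi$, so this is the plaque through $\xi$.

    Thus, for $s$ near one, $C_1(s)$ and $C_2(s)$ are distinct points of one
    $C^1$ submanifold which is tangent to $\Ecs$ at $\xi$. They have the same
    fiber coordinate, and $c_1(s)$ and $c_2(s)$ both lie in the local unstable
    manifold of the fixed point $c_1(1)$ of $G$. As $s \to 1$, the directions of
    the chords from $C_1(s)$ to $C_2(s)$ accumulate on a vector
    $(v,0) \in \Ecs(\xi)$, where $v$ is a non-zero unstable vector for $G$.
    This vector grows at least like $\Theta^n$. As $\Theta > \kappa_2^+$, it
    cannot lie in $F_2^-$, and we have a contradiction.
\end{proof}

\begin{proof}[Proof of item (2) of theorem \ref{thm:book}]
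    On the binding, $\tau = (1 + \sin^2 \theta)/3$. The reflections
    $\theta \mapsto \pi - \theta$ and $\theta \mapsto -\theta$ preserve $\tau$
    and commute with $\gamma$. For $\Ecs$, apply the lemma to the arcs of the
    binding which go from $\theta = 0$ and $\theta = \pi$ to $\theta = \pi/2$.
    For $\Ecu$, use the arcs which go from $\theta = \pm \pi/2$ to
    $\theta = 0$.
\end{proof}

\begin{proof}[Proof of item (3) of theorem \ref{thm:surface}]
    The deck involution $\iota$ of the double cover commutes with $g$ and
    preserves $\tau$. Consider a horizontal ray leaving a point $z \in Z$. It
    is invariant, and $g$ contracts it near $z$ and expands it far from $z$.
    So it contains a first fixed point after $z$, and this point lies in
    $\Lam_+$. Let $c_1$ be the arc from this fixed point to $z$, and let
    $c_2 = \iota \circ c_1$. The second part of the lemma applies.
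\end{proof}

\section{Transitivity} \label{sec:trans}

We end with the observation promised in the introduction. The argument is of
the type used by Selgrade \cite{Selgrade} for linear flows over a chain
recurrent base.

\begin{prop} \label{prop:trans}
    Let $f : M \to M$ be transitive and partially hyperbolic, and let $F$ be a
    continuous invariant subbundle of $TM$. If $\Es \subset F$ at one point,
    then $\Es \subset F$ everywhere. In particular, a transitive skew product
    with a $C^1$ fibration cannot have one fiber tangent to $\Es \oplus \Eu$
    and another tangent to $\Ec$.
\end{prop}

\begin{proof}
    The set $K$ of points where $\Es \subset F$ is closed. It is contained in
    the open set $O$ of points where $F + \Ecu = TM$. If $x \in O$, then $F(x)$
    contains a complement to $\Ecu(x)$. By domination, the backward iterates of
    this complement approach $\Es$, and so the $\alpha$-limit set of $x$ lies
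    in $K$. If $K$ is non-empty, then by transitivity $O$ contains a point
    whose $\alpha$-limit set is all of $M$. Hence $K = M$.
\end{proof}

\end{document}
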